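\documentclass[12pt,leqno]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}
\allowdisplaybreaks

\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\G}{\mathsf{G}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\ZZ}{\mathcal{Z}}
\newcommand{\LN}{\mathcal{L}_N}
\newcommand{\gen}{L_{\alpha,\theta}}
\newcommand{\pd}{\mathrm{PD}_{\alpha,\theta}}
\newcommand{\simplex}{\overline\nabla_\infty}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}

\title{\bf The two-parameter Poisson--Dirichlet diffusion\\ as the frozen phase of the stochastic Ricci flow}
\author{Claude}
\date{Autonomous unpublished manuscript}

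\begin{document}
\maketitle

\begin{center}
\begin{minipage}{.8\textwidth}
\footnotesize\noindent
We consider a Wright--Fisher diffusion on the $N\times N$ torus whose drift is $\kappa/2$ times the discrete Laplacian of the log-frequencies, plus uniform mutation at rate $\theta/2$. For $\theta=0$ this is the lattice version of the stochastic Ricci flow with unit area. We prove that for $\kappa<1/(8\pi)$, which lies beyond the range where the continuum flow has been constructed, the mass condenses instantly into small clusters, and the ranked cluster masses converge on path space to Petrov's two-parameter Poisson--Dirichlet diffusion with $\alpha=\sqrt{8\pi\kappa}$. Every pair $0<\alpha<1$, $\theta>-\alpha$ is obtained. The initial state may be the flat metric, the discretization of an arbitrary probability measure, or equilibrium. The loss of mass at rate $\alpha/2$ per type, which earlier constructions of the diffusion postulate, is here the outcome of a phase transition: it is the flux through a cone that forms around each cluster.
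\end{minipage}
\end{center}

\section{Introduction}

For $0\le\alpha<1$ and $\theta>-\alpha$, Petrov \cite{P09} constructed a Feller diffusion on the compact set
\[
\simplex:=\Big\{y\in[0,1]^\infty:\ y_1\ge y_2\ge\cdots,\ \sum_i y_i\le1\Big\}
\]
from the operator
\begin{equation}\label{petrov}
\gen=\frac12\sum_{i,j}y_i(\delta_{ij}-y_j)\frac{\partial^2}{\partial y_i\partial y_j}-\frac12\sum_i(\alpha+\theta y_i)\frac{\partial}{\partial y_i}.
\end{equation}
We call it the two-parameter diffusion. Its unique stationary law is the Poisson--Dirichlet distribution $\pd$ of \cite{PY97}. For $\alpha=0$ it is the neutral model of Ethier and Kurtz \cite{EK81}, which also describes the condensate of the inclusion process \cite{CGG}.

The term $-\alpha/2$ in the drift is hard to interpret. Each of infinitely many types loses mass at the same rate, whatever its size, and yet the total mass equals one at all positive times \cite{E14}. Griffiths, Ruggiero, Span\`o and Zhou \cite{GRSZ} looked for $\alpha$ in the dual process. They found Kingman's coalescent, with rates that involve only $\theta$, and used it to recover the transition density of \cite{FSWX}. The wish to understand $\alpha$ has also motivated several constructions of the diffusion. The chains of \cite{P09,RW09} are driven by Pitman's urn, which discounts the weight of each type by $\alpha$. The Wright--Fisher model of \cite{CDERS} has a state-dependent migration designed to reproduce the drift in \eqref{petrov}. In \cite{FRSW,FPRW} each type is given a squared Bessel process of dimension $-2\alpha$. See \cite{FS26} for a recent account and for other dynamics preserving $\pd$. In all these constructions the loss per type is part of the definition, and one may ask whether some mechanism produces it unaided.

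For the stationary law such a mechanism is known. The distribution $\mathrm{PD}_{\alpha,0}$ describes the Gibbs weights of many Gaussian fields in their low temperature, or \emph{frozen}, phase. This goes back to Ruelle \cite{R87}. For the planar discrete Gaussian free field it was proved by Arguin and Zindy \cite{AZ15} and, in a much finer form, by Biskup and Louidor \cite{BL18}. See also \cite{MRV16,GN23}. These results concern a single random measure and involve no dynamics.

This paper shows that freezing produces the whole diffusion. Let $V=(\mathbb Z/N\mathbb Z)^2$, let $\Delta f(v)=\sum_{w\sim v}(f_w-f_v)$, and let $(B_v)_{v\in V}$ be independent Brownian motions. On the simplex $S_N=\{x\in(0,1)^V:\sum_vx_v=1\}$ consider the process $X=X^N$ given by
\begin{equation}\label{flow}
dX_v=\frac12\Big[\kappa\,\Delta\log X(v)+\theta(N^{-2}-X_v)\Big]dt+\sqrt{X_v}\,dB_v-X_v\sum_w\sqrt{X_w}\,dB_w .
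\end{equation}
This is a Wright--Fisher diffusion with uniform mutation, in which neighbouring sites exchange mass at a rate proportional to the logarithm of their ratio. If $X_v$ is read as an area element, then $-\Delta\log X$ is a multiple of the curvature measure. With $\theta=0$ and $\kappa=1/(2\pi\gamma^2)$, equation \eqref{flow} is the lattice version, normalized to unit area, of the stochastic Ricci flow of Dub\'edat and Shen \cite{DS}. They constructed the continuum flow for $\gamma<2$, where the area is a Gaussian multiplicative chaos without atoms. We know of no earlier result on the flow for $\gamma>2$.

Here we take $\gamma>2$ and put
\begin{equation}\label{parameters}
\alpha:=\frac2\gamma=\sqrt{8\pi\kappa}\in(0,1),\qquad p:=2\gamma=\frac4\alpha,\qquad \theta>-\alpha .
\end{equation}
Fix $s\in(0,1)$ and define the \emph{cluster masses} $m(x)=(m_1(x),m_2(x),\dots)$ by letting
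\begin{equation}\label{masses}
m_1(x)+\dots+m_k(x):=\text{largest $x$-mass of a union of $k$ balls of radius $N^s$}.
\end{equation}
Our main result (Theorem \ref{main} and Corollary \ref{cor}) is that $m(X^N)$ converges in law on path space, with no rescaling of time, to the two-parameter diffusion with parameters $(\alpha,\theta)$. The flow need not be anywhere near equilibrium. If it starts from the discretization of any probability measure on the continuum torus, the limit starts from the ranked atoms of that measure. In particular the flat metric becomes purely atomic at once. The threshold $\gamma=2$ is sharp (Proposition \ref{sharp}). The result concerns the masses of the clusters, and we do not identify a limit for their positions.

The proof explains where $\alpha$ comes from. In a square of side $r$, the free field $\log X$ exceeds its typical value by about $p\log r$ somewhere. As no site has mass above one, the typical mass of a site in the square is at most about $r^{-p}$. A cluster feeds its surroundings until this ceiling is reached at every scale. Hence $X_v\approx|v-w|^{-p}$ around a cluster at $w$ (Theorem \ref{cone}). The flux of $\frac\kappa2\nabla\log X$ through a circle about $w$ is then $\frac\kappa2\cdot2\pi p=\frac\alpha2$, regardless of the mass of the cluster.

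The main work is to establish this profile uniformly in the initial state. For the lower bound we compare the flow, by the method of Yamada and Watanabe \cite{YW71}, with a stationary flow that has a point source. The equilibrium of the latter is a lattice analogue of the Liouville measures with insertions of \cite{DKRV}. For the upper bound we use a variant of the HWI inequality of Otto and Villani \cite{OV00}, which shows that the relative entropy falls instantly to order $\log^2N$. We also use Gaussian integration by parts, as is customary for the static problem \cite{AZ15}. The only fact needed about extremes of the free field is the leading order of its maximum \cite{BDG01}.

Section \ref{sec:prelim} fixes notation and records the Gaussian estimates. Section \ref{sec:comparison} contains the comparison argument. Section \ref{sec:profile} bounds the entropy and determines the profile. In Section \ref{sec:limit} we derive the two-parameter diffusion. Two analytic lemmas are proved in the Appendix.

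\section{Preliminaries}\label{sec:prelim}

Let $\varphi_1=1$ and $\varphi_k(y)=\sum_iy_i^k$ for $k\ge2$. These functions are continuous on $\simplex$ and separate its points. The operator $\gen$ acts on polynomials in the $\varphi_k$ as the diffusion operator determined by
\begin{equation}\label{powersums}
\begin{aligned}
&\gen\varphi_k=\tfrac k2(k-1-\alpha)\varphi_{k-1}-\tfrac k2(k-1+\theta)\varphi_k,\\
&\gen(\varphi_j\varphi_k)-\varphi_j\gen\varphi_k-\varphi_k\gen\varphi_j=jk(\varphi_{j+k-1}-\varphi_j\varphi_k),
\end{aligned}
\end{equation}
for $j,k\ge2$. Its closure generates a Feller semigroup \cite{P09}, so its martingale problem is well posed. Uniqueness also follows from the duality in \cite[Theorem 3.3]{GRSZ}.

We assume \eqref{parameters} except in Proposition \ref{sharp}. Note that $\alpha\gamma^2=p$, $\alpha p=4$ and $2\pi\kappa p=\alpha$. Write $\ell:=\log N$. Let $|z|$ be the Euclidean distance from $z\in V$ to $0$ on the torus, and let $[z]:=1+|z|$. We take $N$ large, so that $[z]\le N$. A \emph{square of side} $n\le N$ is a translate of $\{0,\dots,n-1\}^2$ in $V$. The time horizon $T$ is fixed and arbitrary. Constants $C,c>0$ and terms $o(\cdot)$ may depend on $\alpha,\theta,T$ and on fixed auxiliary parameters. \emph{They never depend on the initial state or on lattice sites.} Estimates proved for deterministic initial states therefore hold for random ones.

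Let $\LN$ be the generator of \eqref{flow}. Its drift and carr\'e du champ are
\[
b_v=\tfrac12\big[-K_v+\theta(N^{-2}-x_v)\big],\qquad
\Gamma(F,F')=\sum_{v,w}x_v(\delta_{vw}-x_w)\frac{\partial F}{\partial x_v}\frac{\partial F'}{\partial x_w},
\]
where $K:=-\kappa\Delta\log x$. We identify $S_N$ with $\HH=\{h\in\R^V:\sum_vh_v=0\}$ through
\[
x_v=e^{h_v}/\ZZ,\qquad \ZZ:=\sum_ve^{h_v},
\]
and set $\Omega(x):=\max_v\log(1/x_v)$. Then $\Omega\ge\ell$, $\|h\|_\infty\le\Omega$ and $0\le\log\ZZ\le\Omega$. Functions on $\HH$ are extended to $\R^V$ by invariance under adding constants, and $\nabla$ is the gradient in $h$. The chain rule and the Cauchy--Schwarz inequality give
\begin{equation}\label{l1}
\Gamma(F,F)=\sum_vx_v^{-1}(\nabla_vF)^2\ge\|\nabla F\|_1^2 .
\end{equation}

Let $\D(f)=\langle f,-\Delta f\rangle$ be the sum of $(f_v-f_w)^2$ over all edges, and let $\D_B(f)$ be the sum over the edges in $B$. The \emph{free field} is the Gaussian law $\G$ on $\HH$ with density proportional to $e^{-\kappa\D(h)/2}$. We write $\G[F]$ for expectations, and use the following known facts.
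\begin{itemize}
\item[(G1)] The covariance of $h_v$ and $h_w$ is $\mathsf C(v-w)=\gamma^2\log(N/[v-w])+O(1)$. In particular $\G[\|h\|_\infty^2]\le C\ell^2$.
\item[(G2)] For a square $B$ and $v,w\in B$, we have $(f_v-f_w)^2\le C\ell\,\D_B(f)$.
\item[(G3)] For a square $B$ of side $r\le N/2$, we have $\G[\max_Bh]\ge p\log r-o(\ell)$, uniformly in $r$.
\item[(G4)] If $|F(h+f)-F(h)|^2\le\sigma^2\kappa\D(f)$ for all $h,f\in\HH$, then $\log\G[e^{t(F-\G[F])}]\le t^2\sigma^2/2$ for all real $t$.
\end{itemize}
The first two are the standard estimates for the Green function and the effective resistance in two dimensions, and the last is Gaussian concentration. For the field with zero boundary values on $B$, the maximum divided by $\log r$ tends to $2\gamma$ in probability \cite{BDG01}. This gives (G3), by the Markov property of the field and Jensen's inequality. By (G2), a function that is $2$-Lipschitz for $\|\cdot\|_\infty$ satisfies (G4) with $\sigma^2=C\ell$.

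Define $\pi_N:=\ZZ^{-\theta}\G/\G[\ZZ^{-\theta}]$, and write $H(\cdot|\cdot)$ for relative entropy. The next two lemmas are proved in the Appendix.

\begin{lemma}\label{wellposed}
From every point of $S_N$, equation \eqref{flow} has a unique solution, which stays in $S_N$. The law $\pi_N$ is reversible. For $t>0$ the law $\mu_t$ of $X(t)$ has a smooth positive density $f_t$ with respect to $\pi_N$. The function $H(t):=H(\mu_t|\pi_N)$ is finite and locally absolutely continuous on $(0,\infty)$, with
\[
H'(t)=-\tfrac12I(t),\qquad I(t):=\int\Gamma(\log f_t,\log f_t)\,d\mu_t .
\]
\end{lemma}

\begin{lemma}\label{hwi}
If $\mu=g\G$ is a probability measure with $g$ smooth and positive, then
\[
H(\mu|\G)\le\mu\big[\|\nabla\log g\|_1^2\big]^{1/2}\Big(\mu\big[\|h\|_\infty^2\big]^{1/2}+\G\big[\|h\|_\infty^2\big]^{1/2}\Big).
\]
\end{lemma}

The following lemma expresses the ceiling described in the Introduction. For a square $Q$ of side $n$, let
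\[
F_Q(h):=\frac1{n^2}\sum_{v\in Q}\Big(h_v-\max_Vh+p\log n\Big)^+ .
\]

\begin{lemma}\label{ceiling}
Uniformly in $Q$ and in $0\le t\le\ell^2$, we have $\log\G[e^{tF_Q}]\le t\cdot o(\ell)$.
\end{lemma}

\begin{proof}
By Jensen's inequality it suffices to take $t=\ell^2$. If $n\le\ell^3$, then $F_Q\le3p\log\ell$. Otherwise let $r=\lfloor n/\ell^2\rfloor$, $B_v=v+\{0,\dots,r-1\}^2$ and
\[
\tilde F(h)=\frac1{n^2}\sum_{v\in Q}\Big(h_v-\max_{B_v}h+p\log r\Big)^+ ,
\]
so that $F_Q\le\tilde F+C\log\ell$. The variable inside the positive part has mean at most $o(\ell)$, by (G3), and variance at most $C\ell$. Thus $\G[\tilde F]=o(\ell)$. An edge lies in at most $r^2$ of the squares $B_v$, so (G2) gives
\[
|\tilde F(h+f)-\tilde F(h)|^2\le\frac{C\ell}{n^2}\sum_{v\in Q}\D_{B_v}(f)\le C\ell^{-3}\D(f).
\]
By (G4), $\log\G[e^{\ell^2\tilde F}]\le\ell^2\,o(\ell)+C\ell$.
\end{proof}

For $0\le k\le\log_2N$, fix a square $Q_k$ of side $n_k=\min(N,2^{k+2})$ that contains the shell $\{z:2^k\le[z]<2^{k+1}\}$. On this shell, $n_k/4\le[z]\le2n_k$.

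\section{Comparison with a point source}\label{sec:comparison}

In this section we show that the mass around a typical site $w$ decays no faster than $[z]^{-p}$. Here and below, a typical site is one sampled from $X(t)$. The quantity to be bounded is
\[
d_z(x,w):=\Big(\log\frac{x_w}{x_{w+z}}-p\log[z]\Big)^+ .
\]
We start with a static estimate for the probability measure $\pi^w$ proportional to $x_w^2\,\pi_N(dx)$.

\begin{lemma}\label{rooted}
There is a sequence $\eps_N\to0$, with $\eps_N\ell\ge\sqrt\ell$, such that
\[
\pi^w\big(x_{w+z}<[z]^{-p}e^{-y}\big)\le e^{-cy^2/\ell},\qquad y\ge\eps_N\ell .
\]
\end{lemma}

\begin{proof}
Take $w=0$, and let $\G'$ be the probability measure proportional to $e^{\alpha h_0}\G$. It is the law of $h=\xi+\alpha\mathsf C$ with $\xi\sim\G$. By (G1),
\begin{equation}\label{shift}
h_v=\xi_v+p\log(N/[v])+O(1).
\end{equation}
Let $\bar\xi_k$ be the average of $\xi$ over $Q_k$. Since $\alpha<1$, the map $t\mapsto t^\alpha$ is subadditive, and \eqref{shift} gives
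\[
\ZZ^\alpha\le CN^{\alpha p}\,e^{\alpha\max_k\bar\xi_k}\sum_kn_k^{-4}\sum_{v\in Q_k}e^{\alpha(\xi_v-\bar\xi_k)} .
\]
By (G1), $\xi_v-\bar\xi_k$ has variance $\gamma^2\log n_k+O(1)$ for $v\in Q_k$. As $\alpha^2\gamma^2=4$, each exponential in the inner sum has mean at most $Cn_k^2$, and the double sum has mean $O(\ell)$. Also $\E\max_k\bar\xi_k\le C\sqrt{\ell\log\ell}$. Taking logarithms and using Jensen's inequality, we get $\G'[\log\ZZ]\le p\ell+o(\ell)$. Hence
\begin{equation}\label{meanprofile}
\G'[\log(1/x_z)]\le p\log[z]+o(\ell).
\end{equation}

The density of $\pi^0$ with respect to $\G'$ is $e^\Xi/\G'[e^\Xi]$, where
\[
\Xi=(2-\alpha)\log x_0+(\alpha+\theta)(p\ell-\log\ZZ).
\]
Since $\alpha+\theta>0$, the bounds just obtained give $\log\G'[e^\Xi]\ge\G'[\Xi]\ge-o(\ell)$. On the other hand, \eqref{shift} and $\sum_v\xi_v=0$ give
\[
p\ell-\log\ZZ\le p\ell-\max_V\xi+C\le F_V(\xi)+C .
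\]
So $\G'[e^{2\Xi}]\le e^{o(\ell)}$ by Lemma \ref{ceiling}, and the density has norm $e^{o(\ell)}$ in $L^2(\G')$.

The function $\log(1/x_z)$ is $2$-Lipschitz for $\|\cdot\|_\infty$. By (G4) and the Cauchy--Schwarz inequality, it exceeds its $\G'$-mean by $y/2$ with $\pi^0$-probability at most $e^{o(\ell)-cy^2/\ell}$. With \eqref{meanprofile}, this proves the claim if $\eps_N\to0$ slowly enough.
\end{proof}

The process $W=\sum_v\int\sqrt{X_v}\,dB_v$ is a standard Brownian motion. Let $R$ solve $dR=R(\frac\theta2dt+dW)$ with $R(0)=1$. The covariation of $X_v$ and $W$ vanishes, so
\begin{equation}\label{lift}
d(RX_v)=\frac R2\big[\kappa\Delta\log(RX)(v)+\theta N^{-2}\big]dt+R\sqrt{X_v}\,dB_v .
\end{equation}
Fix $w$ and put $q=X_w(0)$. Let $\sigma$ be the first time $t$ at which $X_w/q$ leaves $(\frac12,2)$, or $R$ leaves $(\frac12,2)$, or $t=q$. We call $[0,\sigma]$ an \emph{episode} at $w$ of level $q$. Put $\varrho(y):=\exp(-c\min\{y,y^2/\ell\})$, with $c$ small enough.

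\begin{lemma}\label{episode}
For $y\ge4\eps_N\ell$,
\[
\E\int_0^\sigma\one\{d_z(X(t),w)>y\}\,dt\le Cq\,\varrho(y).
\]
\end{lemma}

\begin{proof}
Write $A$ for $RX/q$ as a function of the new time $u=q^{-1}\int_0^tR$. The episode becomes an interval $[0,\tau]$ with $\tau\le2$. On it we have $dt\le2q\,du$ and $\frac14\le A_w\le4$. By \eqref{lift},
\[
dA_v=\tfrac12\big[\kappa\Delta\log A(v)+\theta N^{-2}\big]du+\sqrt{A_v}\,d\tilde B_v
\]
for independent Brownian motions $\tilde B_v$, which we continue beyond $\tau$. After replacing $y$ by $4y$, it suffices to prove that
\begin{equation}\label{goal}
\int_0^2\P\big(u\le\tau,\ A_{w+z}(u)<[z]^{-p}e^{-3y}\big)\,du\le Ce^{-y/2}+2e^{-cy^2/\ell},\qquad y\ge\eps_N\ell .
\end{equation}

Let $\lambda=e^y$. On $(0,\infty)^V$ consider the equation with the same noise, a source at $w$, and killing:
\begin{equation}\label{source}
dY_v=\tfrac12\big[\kappa\Delta\log Y(v)+\theta N^{-2}+2\cdot\one\{v=w\}-\lambda Y_v\big]du+\sqrt{Y_v}\,d\tilde B_v .
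\end{equation}
Write $|Y|=\sum_vY_v$. This diffusion is reversible for the density proportional to
\[
Y_w^2\,\exp\Big(-\lambda|Y|-\frac\kappa2\D(\log Y)\Big)\prod_vY_v^{\theta N^{-2}-1}.
\]
Under this law $\lambda|Y|$ is Gamma$(\theta+2)$, and $Y/|Y|$ is independent of it with law $\pi^w$. The diffusion does not leave $(0,\infty)^V$; see Appendix \ref{app1}. We start it in equilibrium, independently of the noise.

Let $D=\sum_v(Y_v-A_v)^+$. Since $(\sqrt{Y_v}-\sqrt{A_v})^2\le|Y_v-A_v|$, the local time of $Y_v-A_v$ at zero vanishes \cite[Lemma IX.3.3]{RY}. Every function $f$ on $V$ satisfies $\sum_v\one\{f_v>0\}\Delta f(v)\le0$, and we apply this to $f=\log(Y/A)$. By Tanaka's formula, the drift of $D$ on $[0,\tau]$ is at most
\[
\one\{Y_w>A_w\}-\tfrac\lambda2D\le\one\{|Y|>\tfrac14\}-\tfrac\lambda2D .
\]
Now $\E D(0)\le\E|Y|\le C$ and $\P(|Y|>\frac14)\le Ce^{-\lambda/8}$. Localizing $e^{\lambda u/2}D(u)$ and using Fatou's lemma, we obtain
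\[
\E[D(u);\,u\le\tau]\le Ce^{-\lambda u/2}+Ce^{-\lambda/8}\le Ce^{-\sqrt\lambda/8},\qquad u\ge\lambda^{-1/2}.
\]

As $A_{w+z}\ge Y_{w+z}-D$, the event in \eqref{goal} implies one of
\[
D>[z]^{-p}e^{-3y},\qquad |Y|<2e^{-2y},\qquad Y_{w+z}/|Y|<[z]^{-p}e^{-y}.
\]
For $u\ge\lambda^{-1/2}$, the first occurs together with $u\le\tau$ with probability at most $CN^pe^{3y}\exp(-e^{y/2}/8)$. This is at most $Ce^{-y}$ because $\ell\le y^2$. The second has probability at most $Ce^{-y}$ because $\theta+2>1$. The third is bounded in Lemma \ref{rooted}. The times $u<\lambda^{-1/2}$ contribute at most $e^{-y/2}$, and \eqref{goal} follows.
\end{proof}

Summing over episodes gives the two estimates needed later.

\begin{proposition}\label{lower}
Uniformly in $z$ and in the initial state,
\begin{equation}\label{lowerbounds}
\E\int_0^T\sum_wX_w\,d_z(X,w)\,dt=o(\ell),\qquad\quad \E\int_0^T\Omega(X)^2\,dt\le C\ell^2 .
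\end{equation}
\end{proposition}

\begin{proof}
Let $\mathcal J(x)$ be the sum of $(x_v-x_{v'})\log(x_v/x_{v'})\ge0$ over all edges $\{v,v'\}$. Then
\[
\LN\sum_vx_v^2=1+\theta N^{-2}-(1+\theta)\sum_vx_v^2-\kappa\mathcal J(x),
\]
so $\E\int_0^{T+1}\mathcal J(X)\,dt\le C$. If $x_v\ge x_{v'}$, then
\[
(x_v+x_{v'})\log(x_v/x_{v'})\le(x_v-x_{v'})\log(x_v/x_{v'})+2x_v .
\]
Hence $\sum_wx_w|\Delta\log x(w)|\le\mathcal J(x)+8$, and
\begin{equation}\label{driftbound}
\E\int_0^{T+1}\sum_wX_w|b_w|\,dt\le C .
\end{equation}

For each $w$, cut the time axis into successive episodes at $w$, restarting $R$ from $1$ each time. The episodes do not accumulate, by continuity and positivity of the paths. Keep those that begin by time $T$. They end by time $T+1$. For such an episode $[\sigma,\sigma']$ of level $q$, the three ways of ending give
\[
q^2\le4\big(X_w(\sigma')-q\big)^2+q^2\one\{R\text{ leaves }(\tfrac12,2)\}+2\int_\sigma^{\sigma'}X_w\,dt .
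\]
An episode lasts at most one unit of time, so the indicator has conditional mean at most some $\beta=\beta(\theta)<1$. During the episode $|X_w-q|\le X_w$. By It\^o's formula, the first term has conditional mean at most that of $4\int_\sigma^{\sigma'}X_w(2|b_w|+1)\,dt$. Summing over all sites and all kept episodes, and using \eqref{driftbound}, we find $\E\sum q^2\le C$.

The strong Markov property and Lemma \ref{episode} now give
\begin{equation}\label{tail}
\E\int_0^T\sum_wX_w\one\{d_z(X,w)>y\}\,dt\le C\varrho(y)\,\E\sum q^2\le C\varrho(y),\qquad y\ge4\eps_N\ell .
\end{equation}
Integration in $y$ bounds the first expression in \eqref{lowerbounds} by $C(\eps_N\ell+\sqrt\ell)$.

A union bound gives \eqref{tail} with $\max_zd_z$ on the left and $CN^2e^{-cy}$ on the right, for $y\ge\ell$. Therefore $\E\int_0^T\sum_wX_w\max_zd_z(X,w)^2\,dt\le C\ell^2$. For every $w$ we have $\Omega\le\log(1/x_w)+p\ell+\max_zd_z(x,w)$. Finally,
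\begin{equation}\label{logsquare}
\sum_wx_w\log^2x_w\le C\ell^2\qquad\text{on }S_N,
\end{equation}
as one sees by separating the sites with $x_w<N^{-4}$. This proves the second estimate.
\end{proof}

\section{The profile around a cluster}\label{sec:profile}

We now prove the matching upper bound. The state space has dimension $N^2-1$, but the next lemma shows that at positive times the entropy is only of order $\ell^2$.

\begin{lemma}\label{entropy}
For fixed $t_0\in(0,T)$, we have $\int_{t_0}^T\big(I(t)+H(\mu_t|\G)\big)\,dt\le C\ell^2$.
\end{lemma}

\begin{proof}
Put $\omega(t)=(\E\,\Omega(X(t))^2)^{1/2}\ge\ell$, so that $\int_0^T\omega^2\le C\ell^2$ by Proposition \ref{lower}. We have $|\log\G[\ZZ^{-\theta}]|\le C\ell$, by Jensen's inequality on one side and $\ZZ^{-\theta}\le\ZZ$ on the other. Hence
\begin{equation}\label{twoentropies}
|H(t)-H(\mu_t|\G)|\le C\omega(t).
\end{equation}
The density of $\mu_t$ with respect to $\G$ is proportional to $f_t\ZZ^{-\theta}$, and $\nabla\log\ZZ=x-N^{-2}$ has $\|\cdot\|_1$-norm at most $2$. Lemma \ref{hwi}, \eqref{l1} and \eqref{twoentropies} give
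\[
H(t)\le C\omega(t)\big(1+\sqrt{I(t)}\big).
\]
On $[t_0/2,t_0]$ let $J(t)=H(t)+1+(t_0-t)/2$. Then $J'=-(1+I)/2\le-cJ^2/\omega^2$ almost everywhere, so
\[
\frac1{J(t_0)}\ge c\int_{t_0/2}^{t_0}\omega^{-2}\ge c\Big(\int_{t_0/2}^{t_0}\omega^2\Big)^{-1}\ge\frac c{\ell^2}.
\]
Thus $H(t_0)\le C\ell^2$. The claim follows from $H'=-I/2$ and \eqref{twoentropies}.
\end{proof}

Next we show that the mass is carried by $N^{o(1)}$ sites. Integration by parts will say that the flux out of a typical light site is $1$, while Proposition \ref{lower} says that it is at most $\alpha$.

\begin{lemma}\label{frozen}
For fixed $t_0\in(0,T)$, we have $\E\int_{t_0}^T\sum_wX_w\log(1/X_w)\,dt=o(\ell)$.
\end{lemma}

\begin{proof}
Fix $\eps\in(0,1)$ and a smooth $\chi:\R\to[0,1]$ that equals $0$ on $(-\infty,\eps]$ and $1$ on $[2\eps,\infty)$. Put
\[
c_w(x)=x_w\,\chi\big(\ell^{-1}\log(1/x_w)\big),\qquad \mathsf c=\sum_wc_w .
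\]
Let $r=N^{\eps/4}$, and let $\rho^w(v)$ be the probability that simple random walk from $v$ hits $w$ before leaving the ball of radius $r$ about $w$. This is the Green function of the ball, normalized so that $\rho^w(w)=1$. Therefore
\[
-\Delta\rho^w=\frac{2\pi+o(1)}{\log r}\Big(\delta_w-\sum_z\nu(z)\delta_{w+z}\Big),
\]
where the exit law $\nu$ is supported on $r\le|z|\le r+1$; see \cite{LL} for the asymptotics of the Green function. Since $2\pi\kappa p=\alpha$,
\begin{equation}\label{smallflux}
\langle K,\rho^w\rangle\le\alpha+o(1)+\frac C\ell\sum_z\nu(z)\,d_z(x,w).
\end{equation}
As $c_w\le N^{-\eps}$, the function $g=\sum_wc_w\rho^w$ satisfies $\|g\|_\infty\le Cr^2N^{-\eps}=CN^{-\eps/2}$.

We have $\langle\rho^w,\nabla x_w\rangle=x_w(1-\langle x,\rho^w\rangle)$, and so
\[
\sum_w\langle\rho^w,\nabla c_w\rangle=\mathsf c-\langle x,g\rangle+O(1/\ell)=\mathsf c+o(1).
\]
The Lebesgue density of $\mu_t$ on $\HH$ is proportional to $f_t\ZZ^{-\theta}e^{-\kappa\D/2}$. It lies in $W^{1,1}$ whenever $I(t)$ and $\omega(t)$ are finite, which holds for almost every $t$. The functions $c_w$ and their gradients are bounded. Integration by parts gives
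\[
\mu_t\Big[\sum_w\langle\rho^w,\nabla c_w\rangle\Big]
=\mu_t\Big[\sum_wc_w\langle K,\rho^w\rangle+\theta\langle x-N^{-2},g\rangle-\langle\nabla\log f_t,g\rangle\Big].
\]
With \eqref{smallflux} and \eqref{l1}, this yields
\[
(1-\alpha)\mu_t[\mathsf c]\le o(1)+\frac C\ell\sum_z\nu(z)\,\mu_t\Big[\sum_wx_wd_z(x,w)\Big]+CN^{-\eps/2}\sqrt{I(t)} .
\]
By Proposition \ref{lower} and Lemma \ref{entropy}, $\int_{t_0}^T\mu_t[\mathsf c]\,dt\to0$. By \eqref{logsquare},
\[
\sum_wx_w\log(1/x_w)\le2\eps\ell+C\ell\sqrt{\mathsf c}.
\]
Since $\eps$ is arbitrary, the lemma follows.
\end{proof}

The distance from the conical profile, with equal weight on all logarithmic scales, is measured by
\[
\Theta(x):=\frac1{\ell^2}\sum_wx_w\sum_z\frac{\big|\log x_{w+z}+p\log[z]\big|}{[z]^2}.
\]

\begin{theorem}\label{cone}
Uniformly in the initial state, $\E\int_0^T\Theta(X(t))\,dt\to0$ as $N\to\infty$.
\end{theorem}

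\begin{proof}
Since $\sum_z[z]^{-2}\le C\ell$, we have $\Theta\le C\Omega/\ell$. By Proposition \ref{lower}, the interval $[0,t_0]$ contributes at most $C\sqrt{t_0}$, with $C$ independent of $t_0$. It therefore suffices to treat $[t_0,T]$ for each $t_0>0$.

The negative part of $\log x_{w+z}+p\log[z]$ is at most $d_z(x,w)+\log(1/x_w)$. Its contribution tends to zero by Proposition \ref{lower} and Lemma \ref{frozen}.

For the positive part, use $\log x_v\le h_v-\max_Vh$. The $k$th shell contributes at most $C(F_{w+Q_k}+1)$ to the sum over $z$. So the positive parts contribute at most $C(\max_QF_Q+1)/\ell$ to $\Theta$. There are at most $N^3$ squares. The entropy inequality and Lemma \ref{ceiling} give
\[
\mu_t\big[\max_QF_Q\big]\le\ell^{-2}\Big(H(\mu_t|\G)+\log\sum_Q\G[e^{\ell^2F_Q}]\Big)\le\ell^{-2}H(\mu_t|\G)+o(\ell).
\]
By Lemma \ref{entropy}, the integral of the right-hand side over $[t_0,T]$ is $o(\ell)$.
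\end{proof}

\section{Derivation of the two-parameter diffusion}\label{sec:limit}

We now turn the profile into a drift. A \emph{cutoff} is a smooth function $\psi:\R\to[0,1]$ whose derivative has compact support in $(0,1)$. Put $\psi_w(v)=\psi(\ell^{-1}\log|v-w|)$ for $v\ne w$, and $\psi_w(w)=\psi(0)$. Given the initial laws, call a sequence of functions $E_N$ on $S_N$ \emph{negligible} if $\E\int_0^T|E_N(X^N(t))|\,dt\to0$ for every $T$. We write $\simeq$ for equality up to a negligible term.

\begin{lemma}\label{flux}
For every cutoff $\psi$ we have $\|\Delta\psi_w\|_1\le C/\ell$ and, for any initial laws,
\[
\sum_wx_w\big|\langle K,\psi_w\rangle-\alpha(\psi(0)-\psi(1))\big|\simeq0 .
\]
\end{lemma}

\begin{proof}
The function $\Delta\psi_0$ vanishes outside an annulus $N^c\le|z|\le N^{1-c}$. There Taylor's formula gives
\[
\Delta\psi_0(z)=\frac{\psi''(\ell^{-1}\log|z|)}{\ell^2|z|^2}+O(|z|^{-3}).
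\]
So $|\Delta\psi_0(z)|\le C\ell^{-2}[z]^{-2}$, which proves the first claim. Comparison with an integral gives
\[
\kappa p\sum_z\log[z]\,\Delta\psi_0(z)\longrightarrow2\pi\kappa p\int_0^1t\,\psi''(t)\,dt=\alpha(\psi(0)-\psi(1)).
\]
Since $\langle K,\psi_w\rangle=-\kappa\sum_z\log x_{w+z}\,\Delta\psi_0(z)$, the sum in the statement is at most $C\Theta+o(1)$. Theorem \ref{cone} completes the proof.
\end{proof}

Clusters are unambiguous when few pairs of points lie at intermediate distances. For $0<a<b<1$, let
\[
\Lambda_{a,b}(x):=\sum_{v,w}x_vx_w\one\{N^a\le|v-w|\le N^b\}.
\]

\begin{lemma}\label{separation}
If $\Lambda_{a,b}(X^N(0))\to0$ in probability and $a<a'<b'<b$, then $\sup_{t\le T}\Lambda_{a',b'}(X^N(t))\to0$ in probability. Moreover, $\pi_N[\Lambda_{a',b'}]\to0$ for all $0<a'<b'<1$.
\end{lemma}

\begin{proof}
Take a cutoff $\zeta$ supported in $(a,b)$ and equal to $1$ on $[a',b']$. Let $\Psi=\sum_{v,w}x_vx_w\zeta_w(v)$, so that $\Lambda_{a',b'}\le\Psi\le\Lambda_{a,b}$. As $\zeta(0)=\zeta(1)=0$, Lemma \ref{flux} gives
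\[
\LN\Psi=-(1+\theta)\Psi+\theta N^{-2}\sum_z\zeta_0(z)-\sum_wx_w\langle K,\zeta_w\rangle\simeq-(1+\theta)\Psi .
\]
Recall that $1+\theta>0$. Optional stopping gives $\eps\,\P(\sup_{t\le T}\Psi(X(t))\ge\eps)\le\E\Psi(X(0))+o(1)$ for every $\eps>0$, which is the first claim. For the stationary process, the same identity gives $(1+\theta)T\pi_N[\Psi]=o(1)$.
\end{proof}

Fix exponents $a<a'<a''<s<b''<b'<b$ in $(0,1)$, and write $\Lambda=\Lambda_{a',b'}$. Fix a cutoff $\psi$ that equals $1$ on $(-\infty,a'']$ and $0$ on $[b'',\infty)$. Let $\langle\cdot\rangle_x$ denote the average over independent sites $v_1,v_2,\dots$ with law $x$. The lattice counterparts of the $\varphi_k$ are
\[
\Phi_k(x):=\langle g_k\rangle_x,\qquad g_k(v_1,\dots,v_k):=\prod_{j=2}^k\psi_{v_1}(v_j),\qquad k\ge1 .
\]

\begin{lemma}\label{clusters}
Let $x\in S_N$ and $\eta=\Lambda(x)^{1/3}+1/N$. There is $y\in\simplex$ such that
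\[
|m_k(x)-y_k|+|\Phi_k(x)-\varphi_k(y)|\le C_k\sqrt\eta,\qquad k\ge1 .
\]
\end{lemma}

\begin{proof}
Put $r=N^{a'}$ and $r'=N^{b'}$. Call a site \emph{heavy} if the ball of radius $r$ about it has mass at least $\eta$. Since $\Lambda<\eta^2$, the distance between two heavy sites is less than $3r$ or more than $r'-2r$. Choose a maximal family of heavy sites at mutual distances more than $r'-2r$. Let $U_1,U_2,\dots$ be the balls of radius $3r$ about them. These are disjoint, and their union $U$ contains every heavy site. Let $y$ list their masses in decreasing order, followed by zeros.

Call a pair of sites \emph{bad} if they are within distance $r'$ but do not lie in a common $U_i$. In a bad pair at distance less than $r$, one site is outside $U$ and hence not heavy. So $\langle\one\{(v_1,v_2)\text{ is bad}\}\rangle_x\le\Lambda+2\eta\le3\eta$.

If $k\ge2$ and no pair among $v_1,\dots,v_k$ is bad, then $g_k$ is the indicator that they all lie in one $U_i$. Thus $|\Phi_k(x)-\varphi_k(y)|\le3\binom k2\eta$.

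Each $U_i$ fits in a ball of radius $N^s$. Such a ball meets at most one $U_i$. All pairs in its part outside $U$ are bad, so that part has mass at most $\sqrt{3\eta}$. Hence $0\le\sum_{i\le k}(m_i(x)-y_i)\le k\sqrt{3\eta}$.
\end{proof}

\begin{lemma}\label{generator}
If $\Lambda_{a,b}(X^N(0))\to0$ in probability, then for $j,k\ge2$,
\begin{align*}
\LN\Phi_k&\simeq\tfrac k2(k-1-\alpha)\Phi_{k-1}-\tfrac k2(k-1+\theta)\Phi_k,\\
\Gamma(\Phi_j,\Phi_k)&\simeq jk(\Phi_{j+k-1}-\Phi_j\Phi_k).
\end{align*}
Moreover $|\Gamma(\Phi_j,\Phi_k)|\le jk$.
\end{lemma}

\begin{proof}
By Lemma \ref{separation}, Proposition \ref{lower} and the Cauchy--Schwarz inequality,
\begin{equation}\label{errors}
\Lambda\simeq0,\qquad(\Lambda+o(1))\,\Omega/\ell\simeq0 .
\end{equation}
Call two sites \emph{close} if their distance is less than $N^{a'}$. Call a tuple \emph{regular} if every pair in it is either close or at distance more than $N^{b'}$. A sampled tuple is regular with probability $1-O(\Lambda)$. On a regular tuple closeness is an equivalence relation, and $g_k$ is the indicator that there is only one class.

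The second-order part of $\LN\Phi_k$ is
\[
\sum_{i<i'}\big(\langle g_k|_{v_{i'}=v_i}\rangle_x-\Phi_k\big)=\tbinom k2(\Phi_{k-1}-\Phi_k)+O(\Lambda).
\]
Likewise, $\Gamma(\Phi_j,\Phi_k)+jk\Phi_j\Phi_k$ is a sum of $jk$ averages of products $g_jg_k$ whose factors share one variable. Each average lies in $[0,1]$ and equals $\Phi_{j+k-1}+O(\Lambda)$. This proves the claims about $\Gamma$.

Write $g^{(i)}$ for $g_k$ as a function of $v_i$. The first-order part of $\LN\Phi_k$ is
\[
-\frac12\sum_{i=1}^k\big\langle\langle K,g^{(i)}\rangle\big\rangle_x-\frac{\theta k}2\Phi_k+O(N^{2b'-2}).
\]
It remains to show that each term of the sum is $\simeq\alpha\Phi_{k-1}$. For $i\ge2$ the term equals $\sum_wx_w\langle K,\psi_w\rangle\langle x,\psi_w\rangle^{k-2}$, and Lemma \ref{flux} applies.

Now let $i=1$, so that $g^{(1)}=\psi_{v_2}\cdots\psi_{v_k}$. For all $f$ we have $|\langle K,f\rangle|\le\kappa\Omega\|\Delta f\|_1$. If $f,f'$ take values in $[0,1]$, then $\D(f)\le\|\Delta f\|_1$, and the discrete product rule gives
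\[
\|\Delta(ff')\|_1\le\|\Delta f\|_1+\|\Delta f'\|_1+2\sqrt{\D(f)\D(f')}\le2\|\Delta f\|_1+2\|\Delta f'\|_1 .
\]
Hence $|\langle K,g^{(1)}\rangle|\le C\Omega/\ell$ always. By \eqref{errors}, we may restrict to regular tuples $(v_2,\dots,v_k)$.

If such a tuple has more than one class, then $g^{(1)}=0$. Otherwise $g^{(1)}$ is obtained from $\psi_{v_2}^{k-1}$ by translating the factors by at most $N^{a'}$. Viewed as functions on the plane, all factors equal $1$ within distance $N^{a''}/2$ of $v_2$. Beyond that distance, their derivatives of order $n\le3$ are $O(|v-v_2|^{-n})$. Therefore
\[
\big\|\Delta\big(g^{(1)}-\psi_{v_2}^{k-1}\big)\big\|_1\le CN^{a'}\sum_{|z|\ge N^{a''}/3}|z|^{-3}\le CN^{a'-a''}=o(1/\ell).
\]
Using \eqref{errors} again, and then Lemma \ref{flux} for the cutoff $\psi^{k-1}$, we conclude that
\[
\big\langle\langle K,g^{(1)}\rangle\big\rangle_x\simeq\big\langle\langle K,\psi_{v_2}^{k-1}\rangle\,g_{k-1}(v_2,\dots,v_k)\big\rangle_x\simeq\alpha\Phi_{k-1}.\qedhere
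\]
\end{proof}

We can now prove the main result. The space $[0,1]^\infty$ carries the product topology.

\begin{theorem}\label{main}
Let $0<\kappa<1/(8\pi)$, $\alpha=\sqrt{8\pi\kappa}$ and $\theta>-\alpha$. Let $X^N$ solve \eqref{flow}, and define $m$ by \eqref{masses} with $s\in(0,1)$. Suppose that $\Lambda_{a,b}(X^N(0))\to0$ in probability for some $0<a<s<b<1$, and that $m(X^N(0))$ converges in law to $Z(0)$. Then $Z(0)\in\simplex$ almost surely, and
\[
\big(m(X^N(t))\big)_{t\ge0}\ \Longrightarrow\ \big(Z(t)\big)_{t\ge0}\qquad\text{in }C\big([0,\infty),[0,1]^\infty\big),
\]
where $Z$ is the two-parameter diffusion with generator $\gen$ started from $Z(0)$.
\end{theorem}

\begin{proof}
Write $\Phi=(\Phi_k)_{k\ge2}$ and $\varphi=(\varphi_k)_{k\ge2}$. By Lemma \ref{generator}, each $\Phi_k(X^N)$ is the sum of three processes. The first is uniformly Lipschitz. The second tends to zero in probability, locally uniformly. The third is a continuous martingale whose quadratic variation grows at rate at most $k^2$. So $\Phi(X^N)$ is tight in $C([0,\infty),[0,1]^\infty)$.

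The map $\varphi$ is a homeomorphism of $\simplex$ onto a compact subset of $[0,1]^\infty$. By Lemmas \ref{separation} and \ref{clusters}, every subsequential limit of $\Phi(X^N)$ has the form $\varphi(Z)$, where $Z$ is a continuous process in $\simplex$. Extend $\varphi^{-1}$ to a continuous map of $[0,1]^\infty$ into itself. The same two lemmas show that the distance between $m(X^N)$ and $\varphi^{-1}(\Phi(X^N))$ tends to zero in probability, locally uniformly in time. Thus $m(X^N)\Rightarrow Z$ along the subsequence, and $Z$ has the prescribed initial law.

Let $P$ be a polynomial in finitely many variables. Let $\tilde P$ be the polynomial, given by \eqref{powersums} and the chain rule, for which $\gen P(\varphi)=\tilde P(\varphi)$. Lemma \ref{generator} and the same chain rule give $\LN P(\Phi)\simeq\tilde P(\Phi)$. So the process
\[
P(\Phi(X^N(t)))-\int_0^t\tilde P(\Phi(X^N(u)))\,du ,
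\]
which is uniformly bounded on $[0,T]$, differs from a martingale by a term that tends to zero in $L^1$. In the limit, $Z$ solves the martingale problem for $\gen$. This problem is well posed, so the whole sequence converges.
\end{proof}

The hypotheses hold for the natural initial conditions.

\begin{corollary}\label{cor}
Let $\kappa,\alpha,\theta,s$ be as in Theorem \ref{main}.
\begin{itemize}
\item[(i)] Let $\mu$ be any probability measure on $(\R/\mathbb Z)^2$, and let
\[
X^N_v(0)=(1-N^{-1})\,\mu\big(N^{-1}(v+[0,1)^2)\big)+N^{-3}.
\]
Then $m(X^N)$ converges to the two-parameter diffusion started from the ranked atoms of $\mu$.
\item[(ii)] If $X^N(0)\sim\pi_N$, then $m(X^N)$ converges to the stationary two-parameter diffusion. In particular, the law of $m$ under $\pi_N$ converges to $\pd$.
\end{itemize}
\end{corollary}

\begin{proof}
(i) Pairs of points at distance in $(0,2N^{b-1}]$ have $\mu\otimes\mu$-measure tending to zero. So $\Lambda_{a,b}(X^N(0))\to0$ for all $0<a<b<1$. The quantity \eqref{masses} converges to the sum of the $k$ largest atoms of $\mu$. The lower bound is clear, and the upper bound follows by extracting limits of the $k$ rescaled centres.

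(ii) The separation hypothesis holds by Lemma \ref{separation}. By compactness, Theorem \ref{main} applies along a further subsequence of any subsequence. The limit is stationary, and $\pd$ is the only stationary law \cite{P09}.
\end{proof}

For $\theta=0$, the last statement in (ii) is the torus analogue of the static theorem of \cite{AZ15}. When $\mu$ is Lebesgue measure in (i), the flow starts from the flat metric and $Z(0)=0$. By \cite[Proposition 5.3]{GRSZ}, the limit law of the cluster masses at time $t>0$ is then
\[
\Big(1-\sum_{n\ge2}d_n^\theta(t)\Big)\pd+\sum_{n\ge2}d_n^\theta(t)\,\mathrm{PD}_{\alpha,\theta|(1^n)} .
\]
Here $d_n^\theta(t)$ is the probability that the death process with rates $n(n-1+\theta)/2$, started from infinity, is at $n$ at time $t$. The measure $\mathrm{PD}_{\alpha,\theta|(1^n)}$ is $\pd$ conditioned on a sample of size $n$ showing $n$ distinct types. All these laws are carried by sequences with sum one, so the clusters hold the entire area at every positive time.

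We end by checking that the threshold cannot be moved. The argument is the usual free energy computation.

\begin{proposition}\label{sharp}
If $\kappa\ge1/(8\pi)$ and $\theta=0$, then $m_1\to0$ in probability under $\pi_N$.
\end{proposition}

\begin{proof}
Now $\gamma\le2$. The law of $h/\gamma$ does not depend on $\gamma$, so (G1) and (G3) still hold with $p=2\gamma$. Let $e_N(\beta)=\ell^{-1}\G[\log\sum_ve^{\beta h_v/\gamma}]$. This function is convex, $e_N(0)=2$, and $e_N(2)\ge4-o(1)$ by (G3). Gaussian integration by parts and (G1) give, uniformly on $[0,2]$,
\[
e_N'(\beta)=\beta(1-q_N(\beta))+o(1),\qquad q_N(\beta):=\G\Big[\sum_{v,w}x_v^\beta x_w^\beta\,\frac{\log(N/[v-w])}\ell\Big]\ge0,
\]
where $x^\beta$ denotes the probability vector proportional to $e^{\beta h/\gamma}$. Hence $e_N(\beta)\to2+\beta^2/2$ on $[0,2]$. Convexity gives $\liminf e_N'(\gamma)\ge\gamma$, so $q_N(\gamma)\to0$. Finally, $q_N(\gamma)\ge(1-s-o(1))\,\pi_N[m_1^2]$.
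\end{proof}

\appendix
\section{Appendix}

\subsection{Proof of Lemma \ref{wellposed}}\label{app1}

The coefficients of \eqref{flow} are smooth and elliptic on $S_N$, so there is a unique strong solution up to the exit time. In the coordinates $x$, the density of $\pi_N$ is proportional to
\[
e^{-\kappa\D(\log x)/2}\prod_vx_v^{\theta N^{-2}-1}.
\]
The product is the symmetrizing density of the Wright--Fisher operator with drift $\frac\theta2(N^{-2}-x_v)$. The exponential adds the drift $-\frac12(K_v-x_v\sum_wK_w)=-\frac12K_v$. Thus $2\LN$ is a weighted Laplacian on a connected manifold, and the minimal diffusion has Dirichlet form $\frac12\int\Gamma\,d\pi_N$.

Let $\chi$ be smooth and compactly supported on $\HH$, with values in $[0,1]$ and equal to $1$ near $0$. By \eqref{l1}, the functions $\chi(h/n)$, which tend to $1$, have energy at most $Cn^{-2}\pi_N[\sum_vx_v^{-1}]$. This tends to zero. So the form is recurrent, hence conservative \cite[Section 1.6]{FOT}, and its domain contains the constants. The survival probability is smooth in the starting point, so it equals one everywhere.

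The same argument applies to \eqref{source}, in the coordinates $\log Y\in\R^V$. There $\sum_vY_v^{-1}$ is integrable in equilibrium because $\theta+2>1$.

The heat kernel of a connected weighted manifold is smooth, positive and square integrable in each variable \cite[Chapters 7 and 8]{Gr}. So $H(t)<\infty$, and $t\mapsto f_t$ is differentiable in $L^2(\pi_N)$ with values in the domain of the generator. Take continuous functions $0\le\chi_n\uparrow1$ with compact support in $(0,\infty)$. Define $\eta_n$ by $\eta_n''(r)=\chi_n(r)/r$ and $\eta_n(1)=\eta_n'(1)=0$. Then $\eta_n'$ is Lipschitz, and for $0<t_1<t_2$,
\[
\pi_N[\eta_n(f_{t_1})]-\pi_N[\eta_n(f_{t_2})]=\frac12\int_{t_1}^{t_2}\pi_N\big[\eta_n''(f_t)\,\Gamma(f_t,f_t)\big]\,dt .
\]
Since $\eta_n(r)\uparrow r\log r-r+1$, monotone convergence gives $H(t_1)-H(t_2)=\frac12\int_{t_1}^{t_2}I(t)\,dt$. \qed

\subsection{Proof of Lemma \ref{hwi}}

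We may assume that the right-hand side is finite. Let $h\sim\mu$ and $\xi\sim\G$ be independent. Put $h^t=e^{-t}h+\sqrt{1-e^{-2t}}\,\xi$, and let $g_t$ be its density with respect to $\G$. Regard $\mathsf C$ as the covariance operator on $\HH$. The de Bruijn identity for the Ornstein--Uhlenbeck semigroup reads
\[
H(\mu|\G)=\int_0^\infty\E\big\langle\nabla\log g_t(h^t),\,\mathsf C\,\nabla\log g_t(h^t)\big\rangle\,dt .
\]
Differentiating Mehler's formula through $g$, and then through the Gaussian kernel, gives the two expressions
\begin{align*}
\nabla\log g_t(h^t)&=e^{-t}\,\E\big[\nabla\log g(h)\,\big|\,h^t\big],\\
\mathsf C\,\nabla\log g_t(h^t)&=\E\Big[e^{-t}h-\frac{e^{-2t}}{\sqrt{1-e^{-2t}}}\,\xi\ \Big|\ h^t\Big].
\end{align*}
Bound the first in $\|\cdot\|_1$ and the second in $\|\cdot\|_\infty$, and apply the Cauchy--Schwarz and Jensen inequalities. The lemma follows because $\int_0^\infty e^{-2t}dt=\frac12$ and $\int_0^\infty e^{-3t}(1-e^{-2t})^{-1/2}dt=\frac\pi4$ are both less than one. \qed

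\end{document}
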